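\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Horocycle orbits at polynomial times]{On the exceptional set for horocycle orbits at polynomial times}
\author{Claude}
\date{Autonomous unpublished manuscript}

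\begin{abstract}
Conjectures of Shah and Margulis predict that every horocycle orbit in a compact quotient of $SL_2(\R)$ equidistributes at polynomial times. For arithmetic quotients and polynomials of any degree, we show that the horocycles whose samples are not dense form a family of packing dimension zero. We deduce that \emph{every} orbit is dense at the times $p(m)+q(n)$, for any two non-constant polynomials $p,q$. We also prove equidistribution at polynomial times for almost every point of any ergodic geodesic-invariant measure of positive entropy.
\end{abstract}
\maketitle

\section{Introduction}
Let $G=SL_2(\R)$, let $\Gamma\leq G$ be a cocompact lattice, and let $\mu$ be the invariant probability measure on $X=G/\Gamma$. Put
\[
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
v_t=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
a_\lambda=\begin{pmatrix}\lambda^{1/2}&0\\0&\lambda^{-1/2}\end{pmatrix}.
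\]
By Bourgain's ergodic theorem \cite{Bou89}, the sequence $u_{p(n)}x$ equidistributes for $\mu$-almost every $x$ when $p$ is a non-constant integer polynomial. Conjectures of Shah \cite{Shah} and Margulis \cite{Mar} predict that no point is exceptional.

Results for every point are known only below quadratic growth. Venkatesh \cite{Ven} proved equidistribution at the times $n^{1+\gamma}$ for small $\gamma$. The range was enlarged by Tanis and Vishe \cite{TV}, and to $\gamma<1/13$ by Flaminio, Forni and Tanis \cite{FFT}. In non-compact quotients, Kanigowski and Radziwi\l\l\ \cite{KR} proved that non-periodic orbits are dense at the times $n^{2-\gamma}$, $0<\gamma<1$; see also \cite{And}. For primes and almost primes see \cite{SU,FKR}, and for results in almost every direction see \cite{Kha}.

For polynomials of arbitrary degree $d$, Katz \cite{Katz} bounded the Hausdorff dimension of the set where equidistribution fails. His bound has the form $3-\sigma$ with $0<\sigma\leq 1/(2d)$. It is at best $2.75$ for the squares, and it tends to $\dim X=3$ as the degree grows.

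The exceptional set is a union of horocycles, so its dimension is at least $1$ unless it is empty. We attain this threshold, in every degree, for the density form of the conjecture on arithmetic quotients. The conclusion is analogous to the theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL} on Littlewood's conjecture, and it has consequences for every orbit.

\subsection*{Statement of the results}
Throughout, $p$ is a real polynomial of degree $d\geq1$, and
\[
A_Nf(x)=\frac1N\sum_{n=1}^Nf(u_{p(n)}x).
\]
A point $x_0\in X$ determines a transversal to the flow,
\begin{equation}\label{eq:transversal}
x(e)=a_\lambda v_\xi x_0,\qquad e=(\lambda,\xi)\in[1,2]\times[0,1].
\end{equation}

\begin{defn}
The \emph{exceptional set} $\cE(p)$ consists of the points $x$ for which no subsequence of the measures $\frac1N\sum_{n\leq N}\delta_{u_{p(n)}x}$ converges to $\mu$.
\end{defn}

Our principal result is the following.

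\begin{thm}\label{thm:main}
Let $\Gamma$ be a cocompact arithmetic lattice. Then $\cE(p)$ is a countable union of compact sets, each of which meets every transversal \eqref{eq:transversal} in a set of upper box dimension zero. Hence $\cE(p)$ has packing dimension at most $1$, and in particular
\[
\dim_H\left\{x\in X\mid \{u_{p(n)}x\}_{n\in\N}\text{ is not dense}\right\}\leq1.
\]
\end{thm}

\begin{defn}
A real sequence $\{t_n\}$ \emph{grows polynomially} if $\inf_{n\neq n'}|t_n-t_{n'}|>0$ and $|t_n|\ll n^D$ for some $D$.
\end{defn}

The values of a non-constant polynomial have this property once finitely many are discarded.

\begin{thm}\label{thm:sums}
Let $\{t_n\}$ grow polynomially, and let $x$ be any point of $X$.
\begin{enumerate}
\item If $\Gamma$ is arithmetic, then $\{u_{p(m)+t_n}x\mid m,n\in\N\}$ is dense in $X$.
\item For every cocompact $\Gamma$ and every non-constant real polynomial $q$, the set $\{u_{p(m)+q(l)+t_n}x\mid l,m,n\in\N\}$ is dense in $X$.
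\end{enumerate}
\end{thm}

For example, in a compact arithmetic quotient every orbit is dense at the times $m^d+n^d$, of which only $O(T^{2/d})$ lie below $T$.

For measures which behave alike at all scales we obtain convergence of the whole sequence of averages, in the spirit of Host's theorem \cite{Host}.

\begin{thm}\label{thm:entropy}
Let $\Gamma$ be a cocompact arithmetic lattice.
\begin{enumerate}
\item Let $x_0\in X$, and let $\nu$ be a probability measure on $[0,1]$ which is exact dimensional of positive dimension. Then $\{u_{p(n)}v_\xi x_0\}$ equidistributes for $\nu$-almost every $\xi$.
\item The sequence $\{u_{p(n)}x\}$ equidistributes for almost every $x$ with respect to any $\{a_\lambda\}$-invariant ergodic probability measure of positive entropy.
\end{enumerate}
\end{thm}

Theorems \ref{thm:main} and \ref{thm:entropy} remain true when $n$ is restricted to the primes.

The conjecture itself remains open. The set $\cE(p)$ is contained in the set estimated in \cite{Katz} and may be smaller, and we do not improve Katz's bound for that larger set. We do not treat non-uniform lattices.

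The proof compares many exceptional points at once. Up to a time $T$, the orbits of nearby points of a transversal differ essentially by a shift along the flow. For a well chosen $T$, a set of positive dimension produces a fractal set of shifts. We show that most of these shifts make the samples equidistribute, provided that the samples do not cluster in very small balls. Clustering is then excluded, for every starting point, by an arithmetic argument.

The equidistribution step follows the scheme of B\'enard and He \cite{BH} and of B\'enard, He and Zhang \cite{BHZ}: gain positive dimension, raise it by multislicing, and conclude by mixing. Their multislicing theorem, which rests on Bourgain's projection theorem \cite{Bou10}, is our main external tool. In contrast with those papers, our shifts have no self-similarity and do not come from a random walk.

\subsection*{Organization of the paper}
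In \S\ref{sec:nc} we exclude clustering. This is the only place where arithmeticity is used. In \S\ref{sec:shear} we prove equidistribution for fractal families of shifts. In \S\ref{sec:dim} we construct such families and prove Theorems \ref{thm:main} and \ref{thm:entropy}. In \S\ref{sec:every} we prove Theorem \ref{thm:sums}.

We give $G$ the right-invariant Riemannian metric for which the standard $\mathfrak{sl}_2$-triple is orthonormal. We write $d_X$ for the induced metric on $X$ and $B(y,r)$ for its balls. Two elementary facts will be used repeatedly. The first is the identity
\begin{equation}\label{eq:commute}
u_tv_\xi=v_{\xi/D}\,a_{D^2}\,u_{t/D},\qquad D=1+t\xi>0.
\end{equation}
The second is the \emph{sublevel estimate}: if a real polynomial of degree at most $j$ has a coefficient of size $\gg1$, then the points of $[-1,1]$ where it is $O(r)$ are covered by $O(1)$ intervals of length $r^{1/j}$.

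\section{Proof of a non-concentration estimate}\label{sec:nc}
We use auxiliary polynomials constructed by the geometry of numbers, in the tradition of Bombieri--Pila \cite{BP} and Coppersmith \cite{Cop}.

\begin{prop}\label{prop:nc}
Let $\Gamma$ be a cocompact arithmetic lattice, $d\geq1$ and $0<\rho\leq1$. There is $c>0$ with the following property. Let $q$ be a real polynomial of degree at most $d$ with coefficients bounded by $T^2$. Let $\cN$ be a set of integers in $[0,T^c]$ such that $|q(n)-q(n')|\geq1$ for distinct $n,n'\in\cN$. If the points $u_{q(n)}x$, $n\in\cN$, lie in a ball $B(y,T^{-\rho})$, then $|\cN|\leq T^{o(1)}$ as $T\to\infty$, uniformly in $q,x,y$.
\end{prop}

\begin{proof}
The statement passes to finite covers and finite quotients of $X$, so we may assume the following. The field $F$ is totally real, with ring of integers $\cO_F$. The quaternion division algebra $B$ over $F$ splits at one real place $\sigma_1$ and ramifies at the others. The lattice $\Gamma$ is the group of elements of reduced norm one in an $\cO_F$-order $\cO\subset B$, embedded in $G$ through $\sigma_1$.

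Put $r=T^{-\rho}$ and $K=\lfloor T^c\rfloor$. Write $x=g\Gamma$ and $y=g'\Gamma$, with $g,g'$ in a fixed compact set. For $n\in\cN$ there is $\gamma_n\in\Gamma$ with
\begin{equation}\label{eq:gamma}
u_{q(n)}g\gamma_n=h_ng',\qquad \|h_n-1\|\ll r.
\end{equation}
The module $\cO^*=\operatorname{Hom}_{\cO_F}(\cO,\cO_F)$ is a lattice in $W=\bigoplus_\sigma(B\otimes_\sigma\R)^*$. For $\ell=(\ell^\sigma)\in W$ and $t\in\R$, define a functional on $M_2(\R)$ and a norm on $W$ by
\[
\ell_t(h)=\ell^{\sigma_1}(g^{-1}u_{-q(t)}hg'),\qquad
\|\ell\|_t=\max\Big\{|\ell_t(1)|,\ r\|\ell_t\|,\ \max_{\sigma\neq\sigma_1}\|\ell^\sigma\|\Big\}.
\]
At the ramified places we use the norm dual to the quaternion norm. If $\ell\in\cO^*$ and $n\in\cN$, then by \eqref{eq:gamma} all conjugates of the algebraic integer $\ell(\gamma_n)$ are $O(\|\ell\|_n)$. So there is a constant $c_0>0$ such that $\|\ell\|_n\leq c_0$ forces $\ell(\gamma_n)=0$.

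Fix an integer $J>(15d+4)/\rho$. Let $\cL$ be the set of polynomials $\ell\in\cO^*[t]$ of degree at most $J$ such that $\|\ell(n)\|_n\leq c_0$ for $n=0,\dots,K$. Then
\begin{equation}\label{eq:vanish}
\ell(n)(\gamma_n)=0\qquad(\ell\in\cL,\ n\in\cN).
\end{equation}

\emph{Step 1: a lower bound for $|\cL|$.} The set $\cL$ consists of the lattice points in a symmetric convex body, so $|\cL|$ is at least a constant times the volume of that body. The ramified places contribute a factor $\gg K^{-O(J^2)}$ to this volume.

At $\sigma_1$ we use as coordinates the entries $\psi_{ij}(t)$ of the functional $h\mapsto\ell^{\sigma_1}(t)(g^{-1}hg')$. This change of variables preserves volume. The entries of $\chi(t)=\ell(t)_t$ are
\[
\chi_{1j}=\psi_{1j},\qquad\chi_{2j}=\psi_{2j}-q\psi_{1j}.
\]
Let $\chi^\flat$ be the truncation of $\chi$ to degree $J$. The map $\psi\mapsto\chi^\flat$ also preserves volume, and $\chi-\chi^\flat$ depends only on the top $d$ coefficients of $\chi^\flat$.

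Suppose that these $d$ coefficients have norm at most $T^{-3}K^{-J-d}$. Then their total contribution to $\chi$ is $O(1/T)$ on $[0,K]$. Suppose also that each of the other $J-d+1$ coefficients $\varphi$ satisfies
\[
\max\{|\varphi(1)|,\ r\|\varphi\|\}\leq\frac{c_0}{2(J+1)K^J},
\]
which defines a region of volume $\gg r^{-3}K^{-4J}$. Then the conditions at $\sigma_1$ hold. Since $r\geq1/T$, we obtain
\begin{equation}\label{eq:lower}
|\cL|\gg r^{-3J}\,T^{-15d}\,K^{-CJ^2},
\end{equation}
where $C\geq1$ depends only on $F$ and $d$. We choose $c=1/(CJ^2)$.

\emph{Step 2: three independent polynomials.} Suppose that $\cL$ spans a space of dimension at most $2$ over $F(t)$, and fix $n\in\{0,\dots,J\}$. The functionals $\ell(n)_n$, $\ell\in\cL$, then lie in a real plane and have norm $O(1/r)$. The other components of $\ell(n)$ are bounded.

In these coordinates the elements of $\cO^*$ are uniformly separated. Indeed, write $u_{q(n)}g\gamma=g_n$ with $\gamma\in\Gamma$ and $g_n$ bounded. Precomposition with left multiplication by $\gamma$ preserves $\cO^*$ and the norms at the ramified places. After applying it, what remains is the bounded change of variables $h\mapsto g_n^{-1}hg'$.

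So $\ell(n)$ takes $O(r^{-2})$ values. Since $\ell$ is determined by $\ell(0),\dots,\ell(J)$, we get $|\cL|\ll r^{-2J}T^2$. With \eqref{eq:lower} this gives $T^{\rho J}\ll T^{15d+3}$, which is false for large $T$. Hence $\cL$ contains elements $\ell_1,\ell_2,\ell_3$ which are independent over $F(t)$.

\emph{Step 3: counting.} By interpolation, the coefficients of the $\ell_i$ have height $T^{O(1)}$. Their common kernel over $F(t)$ is spanned by a vector of $3\times3$ minors. Remove the common factor of these minors by Euclid's algorithm, which takes $O(1)$ field operations, and clear denominators. We obtain a generator $\beta\in\cO[t]$ of the kernel, and $\ell_0\in\cO^*[t]$ with
\[
\ell_0(t)(\beta(t))=\Delta\in\cO_F\setminus\{0\}.
\]
All of these have bounded degree and height $T^{O(1)}$.

For all but $O(1)$ integers $n$ the functionals $\ell_1(n),\ell_2(n),\ell_3(n)$ are independent. For such $n\in\cN$, \eqref{eq:vanish} gives $\beta(n)=c_n\gamma_n$ with $c_n\in F$. Here $c_n=\beta(n)\gamma_n^{-1}\in\cO\cap F=\cO_F$, and $c_n$ divides $\Delta$. Moreover $c_n^2=\operatorname{Nrd}\beta(n)$, so the conjugates of $c_n$ are at most $T^{O(1)}$. There are $T^{o(1)}$ ideals dividing $\Delta$, and by Dirichlet's unit theorem each has at most $(\log T)^{O(1)}$ generators of this size. So $c_n$ takes $T^{o(1)}$ values.

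If $\beta$ is not constant, then neither is $\operatorname{Nrd}\beta$, because $B$ is a division algebra. Each value of $c_n$ then arises from $O(1)$ integers $n$, and we are done. If $\beta$ is constant, then these $\gamma_n$ take at most two values. By \eqref{eq:gamma}, $\gamma_n=\gamma_{n'}$ implies $u_{q(n)-q(n')}=h_nh_{n'}^{-1}=1+O(r)$, and hence $n=n'$.
\end{proof}

\section{Equidistribution for sheared families}\label{sec:shear}
In this section $\Gamma$ is any cocompact lattice. All objects depend on a parameter $T$, which tends to infinity in some unbounded set. A quantity is \emph{negligible} if it is $O(T^{-c})$ for some $c>0$. An event is \emph{large} if its complement has negligible probability. Implied constants and the exponent $c$ may depend on any parameter that is fixed as $T\to\infty$.

\begin{defn}\label{def:family}
Let $\eta>0$ and $0<\alpha\leq1$. A \emph{sheared family} of exponent $\alpha$ consists, for each $T$, of a finite probability space $(\Omega,\PP)$, partitions $\cP_k$ of $\Omega$ for $0<k\leq\eta$, and functions
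\[
s:\Omega\to\R,\qquad z_n:\Omega\to X,\qquad w_n:\Omega\to[-1,1]\qquad(1\leq n\leq K)
\]
with the following properties.
\begin{enumerate}
\item[(S1)] On each atom of $\cP_k$, the $z_n$ and $w_n$ are constant and $s$ varies by at most $T^k/100$.
\item[(S2)] For every $\eps>0$ there is $k(\eps)\in(0,\eta]$ such that, whenever $0\leq k'<k\leq k(\eps)$, there is a large set $\Omega'\subset\Omega$ with
\[
\PP(C\cap\Omega'\cap\{s\in I\})\ll T^{-\alpha(k-k')+\eps k}\,\PP(C)
\]
for all atoms $C$ of $\cP_k$ and all intervals $I$ of length $T^{k'}$.
\end{enumerate}
\end{defn}

We study the points $u_sz_n$ through their renormalizations
\[
y^k_n(\omega)=a_{T^{-k}}u_{s(\omega)}z_n(\omega).
\]
If $\omega$ and $\omega_0$ lie in one atom of $\cP_{k+b}$, then
\begin{equation}\label{eq:step}
y^k_n(\omega)=a_{T^b}u_\sigma\,y_n^{k+b}(\omega_0),\qquad
\sigma=\frac{s(\omega)-s(\omega_0)}{T^{k+b}},\qquad|\sigma|\leq\frac1{100}.
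\end{equation}
In probabilities, $n$ and $n'$ are uniform in $\{1,\dots,K\}$, independent of each other and of $\omega$.

\begin{prop}\label{prop:shear}
Suppose that a sheared family satisfies, for some $0<k_*\leq k(\alpha/200)$,
\begin{enumerate}
\item[(S3)] the probability that $d_X(y_n^{k_*},y_{n'}^{k_*})\leq T^{-k_*/3}$ is negligible.
\end{enumerate}
Then for every smooth real $f$ with $\int f\,d\mu=0$, the quantity
\[
\EE\,\Big|\frac1K\sum_{n=1}^Kw_nf(u_sz_n)\Big|
\]
is negligible.
\end{prop}

For the rest of the section we fix such a family.

\begin{defn}
The family has \emph{property $D(\kappa)$} if for every $\theta>0$ and all $k>0$ small enough in terms of $\theta$, there is a large set $\Lambda\subset\Omega\times\{1,\dots,K\}$ such that
\[
\#\{n\mid(\omega,n)\in\Lambda,\ y_n^k(\omega)\in B(y,T^{-\theta k})\}\ll T^{-\kappa\theta k}K
\]
for all $\omega\in\Omega$ and $y\in X$.
\end{defn}

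\subsection{Positive dimension}
The saving in (S3) may be arbitrarily small. We first turn it into a definite dimension at coarser scales. The argument is a finite version of the contraction method of Eskin and Margulis \cite{EM}, applied to pairs of points.

\begin{lem}\label{lem:initial}
Property $D(\alpha/100)$ holds.
\end{lem}

\begin{proof}
Let $Z(k,\rho)$ be the event $d_X(y^k_n,y^k_{n'})\leq T^{-\rho}$. Suppose that $0<b\leq\rho/3$ and $k+b\leq k(\eps)$. Let $\Omega'$ be given by (S2) for the levels $k+3b/4$ and $k+b$. We claim that
\begin{equation}\label{eq:pairs}
\PP\big(\Omega'\cap Z(k,\rho)\setminus Z(k+b,\rho+b/2)\big)\ll T^{-\alpha b/4+\eps(k+b)}.
\end{equation}

Fix $n,n'$ and an atom $C$ of $\cP_{k+b}$ which contains a point $\omega_0$ of this event. The map $a_{T^{-b}}$ is $T^b$-Lipschitz, so
\[
y_{n'}^{k+b}(\omega_0)=\exp(Y)\,y_n^{k+b}(\omega_0),\qquad T^{-\rho-b/2}\ll\|Y\|\ll T^{b-\rho}.
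\]
For $\omega\in C$, the vector $\operatorname{Ad}(a_{T^b}u_\sigma)Y$ has norm $O(T^{2b-\rho})=o(1)$. By \eqref{eq:step}, its norm is therefore comparable to $d_X(y^k_n(\omega),y^k_{n'}(\omega))$. Its upper right entry is $T^b(Y_{12}-2\sigma Y_{11}-\sigma^2Y_{21})$. Thus on $Z(k,\rho)$ we have
\[
|Y_{12}-2\sigma Y_{11}-\sigma^2Y_{21}|\ll T^{-b/2}\|Y\|.
\]
By the sublevel estimate, $s(\omega)$ lies in one of $O(1)$ intervals of length $T^{k+3b/4}$. Now (S2) gives \eqref{eq:pairs}.

Fix $\theta$ and let $k$ be small. Put
\[
\rho_j=\lambda^j\theta k,\qquad k_j=k+2(\rho_j-\rho_0),\qquad b_j=k_{j+1}-k_j.
\]
Since $k$ is small, we can choose $\lambda\in[13/12,7/6]$ and an integer $J$ with $k_J=k_*$, and then $\rho_J\geq k_*/3$. We have $\rho_j/6\leq b_j\leq\rho_j/3$ and $\rho_{j+1}=\rho_j+b_j/2$.

Apply \eqref{eq:pairs} to $(k_j,\rho_j,b_j)$ for $0\leq j<J$. If $\rho_j\geq k$, then $k_{j+1}\leq4\rho_j$, and we take $\eps=\alpha/200$. If $\rho_j<k$, then $k_{j+1}\leq4k\leq4\rho_j/\theta$, and we take $\eps=\alpha\theta/200$, which is allowed when $4k\leq k(\eps)$. In both cases the bound is $O(T^{-\alpha\rho_j/50})$. Let $\Omega''$ be the intersection of the $J$ large sets involved. Summing over $j$ gives
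\[
\PP(\Omega''\cap Z(k,\theta k))\ll T^{-\alpha\theta k/50}+\PP(Z(k_*,k_*/3)).
\]
The exponent in (S3) does not depend on $k$, so the first term dominates when $k$ is small.

Let $\Lambda$ consist of the pairs $(\omega,n)$ such that $\omega\in\Omega''$ and $Z(k,\theta k)$ holds for at most $T^{-\alpha\theta k/100}K$ indices $n'$. This set is large by Markov's inequality. The required bound holds for balls of radius $T^{-\theta k}/2$, and hence, by covering, for balls of twice that radius.
\end{proof}

\subsection{Raising the dimension}
The following is \cite[Theorem 1.6]{BH}, after conjugation by the Weyl element.

\begin{thm}[B\'enard--He]\label{thm:BH}
For every $\kappa_0>0$ there is $\eps>0$ such that the following holds for all sufficiently small $\delta$. Let $\beta\in[\kappa_0,1-\kappa_0]$. Let $\pi$ be a probability measure on $SO(2)$, and let $\nu$ be a Borel measure on the unit ball of $G$. Assume that for $r\in[\delta,\delta^\eps]$, balls of radius $r$ have $\pi$-measure at most $r^{\kappa_0}$ and $\nu$-measure at most $r^{3\beta}$.

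Then for all $\vartheta\in SO(2)$ outside a set of $\pi$-measure at most $\delta^\eps$ there is $G_\vartheta\subset G$, with $\nu(G\setminus G_\vartheta)\leq\delta^\eps$, such that
\[
\nu\big(G_\vartheta\cap\{\vartheta\, v_{\xi_1}a_{\exp(2\xi_2)}u_{\xi_3}\mid(\xi_1,\xi_2,\xi_3)\in R\}\big)\leq\delta^{3(\beta+\eps)/2}
\]
for every axis-parallel box $R$ with sides $1\times\delta^{1/2}\times\delta$ whose center is within $1/4$ of the origin.
\end{thm}

The theorem remains true if $\eps$ is decreased.

\begin{lem}\label{lem:increment}
For every $\zeta>0$ there is $\eps>0$ such that $D(\kappa)$ implies $D(\kappa+\eps)$ for all $\kappa\in[\alpha/100,3-\zeta]$.
\end{lem}

\begin{proof}
Put $\kappa_0=\min\{\alpha/600,\zeta/3\}$, and take $\eps\leq\kappa_0$ from Theorem \ref{thm:BH}. Put $\beta=\kappa/3-\eps/2\in[\kappa_0,1-\kappa_0]$ and $J=\lceil3/\eps^2\rceil$. Fix $\theta$, let $k$ be small, and put $\rho=\theta k$ and $\delta=T^{-2\rho}$. Below, $r$ ranges over $[\delta,\delta^\eps]$, so that $\delta^{-1/J}\leq r^{-\eps/3}$.

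Apply $D(\kappa)$ at the level $k+\rho$ to the radii $\delta^{j/J}$, $1\leq j\leq J$, and let $\Lambda_0$ be the intersection of the resulting sets. For every $\omega_0$ and $y$,
\begin{equation}\label{eq:frostman1}
\frac1K\#\{n\mid(\omega_0,n)\in\Lambda_0,\ y_n^{k+\rho}(\omega_0)\in B(y,r)\}\ll(r\delta^{-1/J})^\kappa\leq r^{\kappa-\eps}.
\end{equation}
Next apply (S2), with $\theta/(J(1+\theta))$ in the role of its $\eps$, to the levels $k+\rho-j\rho/J$ and $k+\rho$, for $1\leq j\leq J$. Let $\Omega'$ be the intersection of the resulting sets. An interval $I$ of length $r$ is contained in one of length $T^{-j\rho/J}\leq r^{1/2}T^{\rho/J}$ for some such $j$. So for every atom $C$ of $\cP_{k+\rho}$, with $\sigma$ as in \eqref{eq:step} for $b=\rho$,
\begin{equation}\label{eq:frostman2}
\PP(C\cap\Omega'\cap\{\sigma\in I\})\ll r^{\alpha/2}\delta^{-1/J}\,\PP(C)\leq r^{\alpha/4}\,\PP(C).
\end{equation}

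Discard the atoms with $\PP(C\cap\Omega')<\PP(C)/2$, whose union has negligible probability. In each remaining atom choose $\omega_0$ so as to minimize the proportion of $n$ with $(\omega_0,n)\notin\Lambda_0$. The average of this proportion over the atoms is negligible.

Partition $X$ into $O(1)$ pieces, each contained in a ball $B(x_i,r_0)$, where $r_0$ is a small constant. Fix an atom $C$ and a piece. Write the points $y_n^{k+\rho}(\omega_0)$ of this piece with $(\omega_0,n)\in\Lambda_0$ as $g_nx_i$, where $g_n$ is within $r_0$ of the identity. Put $\nu=\frac1K\sum\delta_{g_n}$.

Write $u_\sigma=b_\sigma\vartheta_\sigma^{-1}$, where $b_\sigma$ is lower triangular with positive diagonal and $\vartheta_\sigma\in SO(2)$. The map $\sigma\mapsto\vartheta_\sigma$ is bi-Lipschitz for $|\sigma|\leq1/100$. Let $\pi$ be the law of $\vartheta_\sigma$ conditioned on $C\cap\Omega'$. By \eqref{eq:frostman1} and \eqref{eq:frostman2}, Theorem \ref{thm:BH} applies to $\pi$ and $\nu$ for large $T$.

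Let $\Lambda$ consist of the pairs $(\omega,n)$ such that $\omega\in C\cap\Omega'$ for a remaining atom $C$, the rotation $\vartheta=\vartheta_\sigma$ is not exceptional for any piece, $(\omega_0,n)\in\Lambda_0$, and $g_n\in G_\vartheta$. This set is large.

Fix $\omega$, and suppose that $n,n'$ belong to the same piece and that $y^k_{n'}(\omega)=hy^k_n(\omega)$ with $h$ within $r_0T^{-\rho}$ of the identity. The element $h'=(a_{T^\rho}u_\sigma)^{-1}h\,a_{T^\rho}u_\sigma$ is within $O(r_0)$ of the identity. So \eqref{eq:step} gives $g_{n'}=h'g_n$, if $r_0$ is small compared with the injectivity radius. Since $a_{T^\rho}b_\sigma a_{T^{-\rho}}$ is bounded, it follows that
\[
\vartheta^{-1}g_{n'}=v_{O(r_0)}\,a_{1+O(\delta^{1/2})}\,u_{O(\delta)}\,\vartheta^{-1}g_n.
\]
By \eqref{eq:commute}, the coordinates $\xi_2$ and $\xi_3$ of $g_n$ and $g_{n'}$ differ by $O(\delta^{1/2})$ and $O(\delta)$ respectively. Hence the $g_n$ for which $y^k_n(\omega)$ lies in a given ball of radius $T^{-\rho}$ are covered by $O(1)$ of the boxes in Theorem \ref{thm:BH}. The number of such $n$ with $(\omega,n)\in\Lambda$ is therefore
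\[
\ll\delta^{3(\beta+\eps)/2}K=T^{-(\kappa+3\eps/2)\rho}K.\qedhere
\]
\end{proof}

\subsection{Applying quantitative mixing}
\begin{proof}[Proof of Proposition \ref{prop:shear}]
By \cite{Rat} there is $\gamma=\gamma(\Gamma)>0$ with $|\langle f\circ u_t,f\rangle|\ll(1+|t|)^{-\gamma}$. Put $\zeta=\min\{\alpha/16,\gamma/8\}$. Lemmas \ref{lem:initial} and \ref{lem:increment} give $D(3-\zeta)$. Fix a small $k$, put $L=T^k$, and let $\Lambda$ be the set given by $D(3-\zeta)$ for $\theta=2$. Let $\Omega'$ be given by (S2) for the levels $k/2$ and $k$, with $\eps=\alpha/4$.

In each atom $C$ of $\cP_k$ choose $\omega_0$ so as to minimize the proportion of $n$ with $(\omega_0,n)\notin\Lambda$. Let $\iota(\omega)$ be the sign of $\sum_nw_nf(u_sz_n)$, and put
\[
m_C=\frac1K\sum_{n:\,(\omega_0,n)\in\Lambda}\delta_{y_n^k(\omega_0)},\qquad
\Phi_C(y)=\EE\big[1_{\Omega'}\,\iota\,f(u_{s-s(\omega_0)}a_Ly)\mid C\big].
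\]
Up to a negligible error, the quantity to be estimated is at most $\sum_C\PP(C)\int|\Phi_C|\,dm_C$.

The function $\Phi_C$ is $O(L)$-Lipschitz, because $u_{s-s(\omega_0)}a_L=a_Lu_\sigma$ with $|\sigma|\leq1$. Spreading each atom of $m_C$ over a ball of radius $L^{-2}$ gives a measure of mass at most $1$ and density $O(L^{2\zeta})$. By the Cauchy--Schwarz inequality,
\[
\int|\Phi_C|\,dm_C\ll L^\zeta\|\Phi_C\|_{L^2(\mu)}+L^{-1}.
\]
Expand $\|\Phi_C\|^2_{L^2(\mu)}$ as an average over pairs $\omega,\omega'\in C$. By (S2), the pairs in $\Omega'$ with $|s(\omega)-s(\omega')|\leq L^{1/2}$ have conditional probability $O(L^{-\alpha/4})$. The other pairs contribute $O(L^{-\gamma/2})$ by mixing. Thus $\|\Phi_C\|_{L^2(\mu)}\ll L^{-2\zeta}$, and the proposition follows.
\end{proof}

\section{Bounding the exceptional set}\label{sec:dim}
Fix a transversal \eqref{eq:transversal}. Let $\cR_k$ be the partition of the plane into dyadic rectangles whose sides are the largest powers of $2$ not exceeding $T^{k-1}$ and $T^{k-2}$. We write $\cR_k(e)$ for the rectangle containing $e$.

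\begin{defn}
Let $0<\alpha\leq1$. Finitely supported probability measures $\nu_T$ on $[1,2]\times[0,1]$, indexed by an unbounded set of $T$, are \emph{$\alpha$-regular} if for every $\eps>0$, all sufficiently small $k>0$ and every $0\leq k'<k$, the inequality
\begin{equation}\label{eq:regular}
\nu_T(\cR_{k'}(e))\leq T^{-\alpha(k-k')+\eps k}\,\nu_T(\cR_k(e))
\end{equation}
holds on a large set of $e$.
\end{defn}

\subsection{Choosing the time scale}
The shape of the rectangles changes with $T$, so regular measures cannot be read off from a single tree of cubes. We find them by differentiating an entropy function of two variables.

\begin{lem}\label{lem:profile}
Every set $E\subset[1,2]\times[0,1]$ of positive upper box dimension supports $\alpha$-regular measures, for some $\alpha>0$.
\end{lem}

\begin{proof}
There are $\alpha_0>0$, a sequence $Q\to\infty$, and $Q^{-1}$-separated sets $E_Q\subset E$ with $|E_Q|\geq Q^{\alpha_0}$. For $(i,j)\in[0,2]^2$ let $\cD_{i,j}$ be the dyadic partition whose sides are the largest powers of $2$ not exceeding $Q^{-i}$ and $Q^{-j}$.

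Given an integer $M$, classify the points $e\in E_Q$ by the integers
\[
\Big\lfloor M\log_Q\frac{|E_Q|}{|E_Q\cap\cD_{i,j}(e)|}\Big\rfloor,\qquad(i,j)\in[0,2]^2\cap\tfrac1M\mathbb{Z}^2.
\]
There are $O_M(1)$ classes. Let $\nu$ be the uniform measure on a largest one. If its integer at $(i,j)$ is $l$, then its support meets at most $Q^{(l+1)/M}$ rectangles of $\cD_{i,j}$, each of mass $O_M(Q^{-l/M})$.

Let $M\to\infty$ slowly with $Q$, and pass to a subsequence. We obtain a function $h$ on $[0,2]^2$, non-decreasing and $1$-Lipschitz in each variable, such that the support of $\nu$ meets $Q^{h(i,j)+o(1)}$ rectangles of $\cD_{i,j}$, each of mass at most $Q^{-h(i,j)+o(1)}$. For each $(i,j)$ and $\eps'>0$ it follows that
\begin{equation}\label{eq:uniform}
Q^{-h(i,j)-\eps'}\leq\nu(\cD_{i,j}(e))\leq Q^{-h(i,j)+\eps'}
\end{equation}
outside a set of measure $O(Q^{-\eps'/2})$. Also $h(0,0)=0$ and $h(1,2)\geq\alpha_0$.

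The Shannon entropy of $\cD_{i,j}$ is $(h(i,j)+o(1))\log Q$. Submodularity of entropy therefore gives
\[
h(i',j)+h(i,j')\geq h(i,j)+h(i',j')\qquad(i\leq i',\ j\leq j').
\]
So there is a finite measure $\varpi$ on $(0,2]^2$ with
\[
\varpi((0,i]\times(0,j])=h(i,0)+h(0,j)-h(i,j).
\]
For $j\geq2i$, split this rectangle along the line $y=2x$. This yields
\begin{equation}\label{eq:split}
h(i,j)=h_1(i)+h_2(j)+\varpi\{(x,y)\mid2i<2x<y\leq j\},
\end{equation}
where
\[
h_1(i)=h(i,0)-\varpi\{x\leq i,\ y\leq2x\},\qquad h_2(j)=h(0,j)-\varpi\{2x<y\leq j\}.
\]
Both functions have bounded variation, so they are differentiable almost everywhere.

Take $(i,j)=(\tau-k,2\tau-k)$ with $\tau\in(0,1)$. For $\zeta>0$ let $\varpi_\zeta$ be the projection to the first coordinate of the restriction of $\varpi$ to $\{0<y-2x<\zeta\}$. For $k<\zeta$, the last term of \eqref{eq:split} is at most $\varpi_\zeta((\tau-k,\tau))$. The total mass of $\varpi_\zeta$ tends to $0$ with $\zeta$. By Lebesgue's differentiation theorem, that term is therefore $o(k)$ as $k\to0$, for almost every $\tau$. Hence for almost every $\tau$ there is $\alpha(\tau)$ with
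\begin{equation}\label{eq:linear}
h(\tau-k,2\tau-k)=h(\tau,2\tau)-\alpha(\tau)k+o(k).
\end{equation}
Since $h(\tau-k,2\tau-k)\leq h(\tau-k/2,2\tau-k)$, we have $2\alpha(\tau)\geq\frac{d}{d\tau}h(\tau,2\tau)$ almost everywhere. The right side has integral $h(1,2)>0$, so we may fix $\tau$ with $\alpha(\tau)>0$.

Put $T=Q^\tau$ and $\nu_T=\nu$. Then $\cR_k=\cD_{\tau-\tau k,\,2\tau-\tau k}$, and \eqref{eq:regular} follows from \eqref{eq:uniform} and \eqref{eq:linear}, with $\alpha=\min\{\alpha(\tau),1\}$.
\end{proof}

\subsection{Constructing a sheared family}\label{sub:construct}
Let $\nu_T$ be $\alpha$-regular. Let $N=N(T)$ satisfy
\begin{equation}\label{eq:N}
N^d\asymp T,\qquad|p(n)|\leq T/200\quad(1\leq n\leq N).
\end{equation}
Put $\eta=1/(4d)$ and $H=\lfloor T^\eta\rfloor$. For $e=(\lambda,\xi)$, let $e_0=(\lambda_0,\xi_0)$ be the lower left corner of $\cR_\eta(e)$. Then
\[
x(e)=a_{1+\beta}v_\gamma\,x(e_0),\qquad\beta=\frac{\lambda-\lambda_0}{\lambda_0},\qquad\gamma=\frac{\xi-\xi_0}{\lambda_0}.
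\]
Let $\Omega$ be the set of pairs $(e,m)$, where $e$ has law $\nu_T$ and, independently, $m$ is a uniformly chosen multiple of $H$ in $[H,N-H]$. Two pairs lie in the same atom of $\cP_k$ if they have the same $m$ and the same $\cR_k(e)$. Put
\[
s(e,m)=-\beta p(m)-\gamma p(m)^2.
\]
By \eqref{eq:N}, $s$ varies by at most $T^k/100$ on each atom of $\cP_k$.

\begin{obs}\label{obs:shear}
If $|t-p(m)|\ll T^{1-2\eta}$, then
\[
d_X\big(u_tx(e),\,u_{s(e,m)}u_tx(e_0)\big)\ll T^{-\eta}.
\]
\end{obs}

\begin{proof}
We have $|\beta|\leq T^{\eta-1}$ and $|\gamma|\leq T^{\eta-2}$. By \eqref{eq:commute}, $u_ta_{1+\beta}v_\gamma=hu_{t'}$, where $h=1+O(T^{\eta-1})$ and
\[
t'=\frac t{1+\beta+\gamma t}=t-\beta t-\gamma t^2+O(T^{2\eta-1})=t+s(e,m)+O(T^{-\eta}).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:S2}
Property \textup{(S2)} holds with the exponent $\alpha'=\alpha/(4d)$.
\end{lem}

\begin{proof}
Fix $\eps>0$, let $k$ be small and let $0\leq k'<k$. Put $k''=(k+k')/2$, and let $E'$ be the large set on which \eqref{eq:regular} holds for the levels $k''$ and $k$. Put
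\[
V(e,m)=\frac{\nu_T\{e'\in E'\cap\cR_k(e)\mid|s(e',m)-s(e,m)|\leq T^{k'}\}}{\nu_T(\cR_k(e))}.
\]
The points $e'$ in $\cR_{k''}(e)$ or in an adjacent rectangle contribute $O(T^{-\alpha(k-k')/2+\eps k})$ to $V$.

Any other $e'\in\cR_k(e)$ satisfies $T|\beta'-\beta|+T^2|\gamma'-\gamma|\gg T^{k''}$. As polynomials in $m/N$, the functions $p(m)/T$ and $p(m)^2/T^2$ are uniformly linearly independent. So $s(e',m)-s(e,m)$ is a polynomial in $m/N$ of degree at most $2d$ with a coefficient of size $\gg T^{k''}$. By the sublevel estimate, the proportion of $m$ for which its absolute value is at most $T^{k'}$ is
\[
\ll T^{-(k-k')/(4d)}+H/N\ll T^{-(k-k')/(4d)}.
\]
Hence $\EE V\ll T^{-\alpha'(k-k')+\eps k}$. By Markov's inequality, the set
\[
\Omega'=\{(e,m)\mid e\in E',\ V(e,m)\leq T^{-\alpha'(k-k')+2\eps k}\}
\]
is large. If $I$ has length $T^{k'}$ and $C\cap\Omega'\cap\{s\in I\}$ contains a point $(e,m)$, then this set has probability at most $V(e,m)\PP(C)$. Since $\eps$ was arbitrary, (S2) follows.
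\end{proof}

\begin{prop}\label{prop:main}
Let $\Gamma$ be arithmetic, let $\nu_T$ be $\alpha$-regular, and assume \eqref{eq:N}. For every $w:\N\to[-1,1]$ and every smooth real $f$ with $\int f\,d\mu=0$, the quantity
\[
\int\Big|\frac1N\sum_{n=1}^Nw(n)f(u_{p(n)}x(e))\Big|\,d\nu_T(e)
\]
is negligible.
\end{prop}

\begin{proof}
Complete the sheared family by taking
\[
K=H,\qquad z_n(e,m)=u_{p(m+n)}x(e_0),\qquad w_n(e,m)=w(m+n).
\]
The intervals $(m,m+H]$ cover all but $O(H)$ of the integers up to $N$, and $|p(m+n)-p(m)|\ll T^{1-3\eta}$. By Observation \ref{obs:shear}, Lemma \ref{lem:S2} and Proposition \ref{prop:shear}, it is enough to verify (S3) for $k_*=\min\{k(\alpha'/200),\eta/2\}$.

For fixed $\omega=(e,m)$ we have $y_n^{k_*}=u_{p(m+n)/T^{k_*}}x'$, where $x'$ does not depend on $n$. There is $c_1>0$ such that $|p(n)-p(n')|\geq c_1|n-n'|$ for all large $n,n'$. Let $c\leq\eta/4$ be admissible in Proposition \ref{prop:nc} for $\rho=k_*/3$. Split $\{1,\dots,K\}$ into arithmetic progressions of common difference $\lceil T^{k_*}/c_1\rceil$ and of length between $T^c/3$ and $T^c$.

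Along each progression, $p(m+n)/T^{k_*}$ is a polynomial in the index, with coefficients $O(T)$ and with $1$-separated values. By Proposition \ref{prop:nc}, each progression places at most $T^{o(1)}$ points in any ball of radius $T^{-k_*/3}$. So the probability in (S3) is at most $T^{-c+o(1)}$.
\end{proof}

\subsection{Proofs of the dimension and equidistribution theorems}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose smooth real functions $f_i$ of mean zero, with $\|f_i\|_\infty\leq2^{-i}$, whose span is dense among the continuous functions of mean zero. Put $D_N=\sum_i|A_Nf_i|$. Then $\cE(p)$ is the union of the compact sets
\[
\cE_j=\{x\mid D_N(x)\geq1/j\text{ for all }N\geq j\}.
\]
Suppose that $E=\{e\mid x(e)\in\cE_j\}$ has positive upper box dimension. By Lemma \ref{lem:profile} it supports regular measures $\nu_T$. Choose $N$ as in \eqref{eq:N}. Proposition \ref{prop:main} gives $\int D_N(x(e))\,d\nu_T\to0$, which contradicts the definition of $\cE_j$.

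The set $\cE(p)$ is invariant under $\{u_t\}$, and $X$ is covered by finitely many flow boxes $\{u_tx(e)\mid|t|\leq1\}$. So $\cE(p)$ is covered by countably many Lipschitz images of sets $[-1,1]\times E$, with $E$ of upper box dimension zero. Its packing dimension is therefore at most $1$. Finally, a point whose samples are not dense belongs to $\cE(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let $\alpha$ be the dimension of $\nu$. By Egorov's theorem it suffices to treat the normalized restriction $\nu'$ of $\nu$ to a set on which $\log\nu(B(\xi,r))/\log r\to\alpha$ uniformly. This set meets at most $r^{-\alpha-o(1)}$ dyadic intervals of length $r$, and each has $\nu'$-mass at most $r^{\alpha-o(1)}$.

For each large $T$, move the $\nu'$-mass of every dyadic interval of length about $T^{-3}$ to its left endpoint, and regard the result as a measure $\nu_T$ on $\{1\}\times[0,1]$. As in \eqref{eq:uniform}, these measures are $\alpha$-regular. Under \eqref{eq:N}, moving $\xi$ by $O(T^{-3})$ changes $A_Nf(v_\xi x_0)$ by $O(1/T)$. So for smooth $f$ of mean zero, Proposition \ref{prop:main} gives
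\[
\int|A_Nf(v_\xi x_0)|\,d\nu'(\xi)\ll N^{-c}
\]
for some $c>0$ and all $N$. These integrals are summable along each sequence $N_j=\lfloor(1+1/i)^j\rfloor$, so $A_{N_j}f\to0$ almost everywhere. Since $f$ is bounded and $i$ is arbitrary, the whole sequence converges, as in \cite[Lemma 2.2]{Katz}. A countable family of test functions gives (1).

For (2), the stable manifolds of the geodesic flow are the orbits of $\{v_\xi\}$. By Ledrappier and Young \cite{LY}, the conditional measures of an ergodic measure along them are exact dimensional, and their dimension is positive when the entropy is. Apply (1) to these conditional measures.
\end{proof}

\begin{rem}
To restrict $n$ to the primes, let $w$ be their indicator function in Proposition \ref{prop:main}. The power saving absorbs the factor $\log N$ in the normalization, and both proofs go through unchanged.
\end{rem}

\section{Dense orbits for every starting point}\label{sec:every}
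The link with Theorem \ref{thm:sums} is that a polynomially growing sequence of times always leaves a trace of positive box dimension on some transversal.

\begin{lem}\label{lem:trace}
Let $\Gamma$ be cocompact, let $\{t_n\}$ grow polynomially, and let $S\subset\R$. Suppose that $\{u_{t+t_n}x\mid t\in S,\ n\in\N\}$ is not dense for some $x\in X$. Then there are a transversal \eqref{eq:transversal} and a non-empty open set $O'\subset X$ such that
\[
E=\{e\mid u_tx(e)\notin O'\text{ for all }t\in S\}
\]
has positive upper box dimension.
\end{lem}

\begin{proof}
Let $O$ be a non-empty open set which contains none of the points $u_{t+t_n}x$. Choose a non-empty open set $O'$ and $0<r_0<\frac14\inf_{n\neq n'}|t_n-t_{n'}|$ such that $u_rO'\subset O$ for $|r|\leq r_0$. Cover $X$ by finitely many boxes $\{u_rx(e)\mid|r|\leq r_0\}$. For infinitely many $M$, one fixed box contains $\gg M$ of the points $u_{t_n}x$ with $n\leq M$. Write these as $u_{r_n}x(e_n)$. Then $e_n\in E$.

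For $n\neq n'$ we have
\[
x(e_{n'})=u_tx(e_n)=a_{1+\beta}v_\gamma x(e_n),
\]
where $0<|t|\ll M^D$ and $|\beta|+|\gamma|\ll|e_n-e_{n'}|$. Put $R=M^{D+1}$ and $y=a_{1/R}x(e_n)$. Then $u_{t/R}y=a_{1+\beta}v_{R\gamma}y$. If $|e_n-e_{n'}|\leq M^{-D-2}$, both group elements are within $O(1/M)$ of the identity. For large $M$ they must then be equal, which is impossible because $t\neq0$. So $E$ contains $\gg M$ points which are $M^{-D-2}$-separated.
\end{proof}

Given $O'$, fix a smooth non-zero $\varphi\geq0$ supported in $O'$, and put $f=\varphi-\int\varphi\,d\mu$. This function has mean zero and is a non-zero constant outside $O'$.

\begin{proof}[Proof of Theorem \ref{thm:sums}(1)]
If the assertion fails, Lemma \ref{lem:trace} applies with $S=p(\N)$. By Lemma \ref{lem:profile}, the set $E$ supports regular measures. But $A_Nf(x(e))=-\int\varphi\,d\mu$ for all $e\in E$ and all $N$, which contradicts Proposition \ref{prop:main}.
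\end{proof}

\subsection{Removing the dependence on arithmeticity}
Arithmeticity served only to verify (S3). A third summand does the same, by spreading the samples along a short horocycle.

\begin{proof}[Proof of Theorem \ref{thm:sums}(2)]
If the assertion fails, Lemma \ref{lem:trace} applies with $S=p(\N)+q(\N)$. Take regular measures on $E$, and construct $\Omega$, $\cP_k$ and $s$ as in \S\ref{sub:construct}. Put $k_*=\min\{k(\alpha'/200),\eta/2\}$ and $d'=\deg q$. For a small constant $c_2>0$ put
\[
K=\lfloor c_2T^{k_*/d'}\rfloor,\qquad z_n(e,m)=u_{p(m)+q(n)}x(e_0),\qquad w_n=1.
\]
By Lemma \ref{lem:S2} this is a sheared family.

For fixed $\omega$, the points $y_n^{k_*}=u_{q(n)/T^{k_*}}x'$ lie on a horocycle arc much shorter than the injectivity radius. Two of them are therefore within $T^{-k_*/3}$ of each other only if $|q(n)-q(n')|\ll T^{2k_*/3}$. For given $n$ this holds for $O(T^{2k_*/(3d')})$ indices $n'$, so (S3) holds.

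Since $|q(n)|\ll T^{k_*}\leq T^{1-2\eta}$ for $n\leq K$, Observation \ref{obs:shear} and Proposition \ref{prop:shear} show that
\[
\EE\,\Big|\frac1K\sum_{n=1}^Kf(u_{p(m)+q(n)}x(e))\Big|\longrightarrow0.
\]
But every term of the sum equals $-\int\varphi\,d\mu$, because $e\in E$. This contradiction completes the proof.
\end{proof}

\end{document}
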